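\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem*{thmw}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\To}{\rightarrow}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Int}{\mathrm{Int}\,}
\newcommand{\CC}{\mathcal{C}}

\title[Branched coverings of bounded degree]{Branched coverings of spheres of polynomially bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every closed oriented smooth $n$-manifold is a branched cover of the $n$-sphere of a degree that is bounded by a polynomial in $n$. For the $n$-torus the least possible degree is $n$.
\end{abstract}
\maketitle

\section{Introduction}

We call a piecewise linear (PL) map from a closed, connected, oriented $n$-manifold $M$ to the sphere $S^n$ a \emph{branched covering} if, in suitable triangulations, it is simplicial and restricts to an orientation preserving homeomorphism on each $n$-simplex. Such a map is an ordinary covering outside a set of codimension two. Alexander showed in 1920 that branched coverings always exist \cite{Al}, but the degree of his covering grows with the number of simplices of $M$. Let $d(n)\leq\infty$ be the least number such that every smooth $M$ of dimension $n$ admits a branched covering of degree at most $d(n)$. In this paper we show that $d(n)$ is finite.

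\begin{thmw}
There is a constant $C$ such that every closed, connected, oriented smooth manifold of dimension $n\geq 5$ admits a branched covering onto $S^n$ of each degree $d\geq Cn^8$. The $n$-torus admits a branched covering onto $S^n$ of degree $n$, and none of smaller degree.
\end{thmw}

The equality $d(2)=2$ is classical. Hilden, Hirsch and Montesinos proved $d(3)=3$ in 1974 \cite{Hi,Hir,Mo}, and Piergallini proved $d(4)=4$ in 1995 \cite{Pi}. Berstein and Edmonds showed that the $n$-torus requires degree at least $n$ \cite{BE}. It is a long-standing question whether $d(n)=n$ holds in general. For $n\geq 5$ we know of no earlier upper bound in terms of $n$ alone. Gromov has studied the related problem of bounding the number of preimages for maps $M\To\R^n$, which are allowed to fold \cite{Gr}.

Our approach has some resemblance to Lange's proof that the quotient of $\R^n$ by a finite group generated by rotations is a PL manifold \cite{La}. There, a quotient is assembled by gluing fundamental domains and is recognized by collapsing and coning, and its singular points are controlled by an induction over isotropy groups. In our setting there is no group. We start with a map $M\To S^n$ whose fibers are graphs. Then we insert fundamental domains of rotations, one for each sheet, until all cycles in the fibers are cut. The quotient of $M$ by the remaining trees is again $M$, and it is a branched cover of the sphere. Near the singular points the cuts are found by solving the same problem in the link and taking the cone. This induction over links resembles the induction over isotropy groups.

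We also use Cohen's theorem on maps with collapsible fibers \cite{Co} and Stein factorizations of maps with one-dimensional fibers (cf. \cite{CT}). Our colouring lemma is a variant of Ostrand's coloured covers \cite{Os}, and joining many balls into one by tubes is familiar from ball coverings \cite{KT}.

Notice that we do not prove $d(n)=n$, and that we treat a nonsmoothable PL manifold only if it has a triangulation as in Lemma \ref{lem:whitney}. In Section \ref{sec:outlook} we isolate a condition that would give the degree $n$.

\section{Notation}

All maps are PL, and smooth manifolds carry their Whitehead PL structure. The letter $M$ denotes a closed, connected, oriented PL $n$-manifold. We write $P*Q$ for a join and set $\dim\emptyset=-\infty$. For a simplex $\tau$ of a complex we denote its barycenter by $b(\tau)$. We write $\beta_\tau$ for the barycentric coordinate of the vertex $b(\tau)$ in the barycentric subdivision, and $\St(\tau)=\{\beta_\tau>0\}$ for the open star of this vertex.

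\section{Preliminaries}

\subsection{Balls}
We use the following facts from \cite[Ch.~1, 3, 4]{RS}. A homeomorphism between the boundaries of two balls extends to the balls by coning. A compact collapsible manifold is a ball, and so is a regular neighborhood of a collapsible polyhedron in a manifold with boundary.

We call an $(n-1)$-ball in $S^n$ \emph{flat} if the pair is homeomorphic to $(S^{n-2}*S^1,S^{n-2}*\mathrm{pt})$. This holds if and only if the ball is locally flat. Flatness passes to $(n-1)$-balls contained in a flat ball and to links of boundary simplices. It also passes from a ball in the link of a simplex to its join with this simplex.

\subsection{Simplicial maps}\label{sub:simplicial}
Let $f:M\To Y$ be simplicial. Any two fibers over the same open simplex are homeomorphic by a map that respects all subcomplexes of $M$. Collapsing each component of each fiber to a point gives the \emph{Stein factorization} $M\To K\To Y$. After subdivision both of its maps are simplicial, and the second one is finite-to-one.

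We call a nonempty compact polyhedron $C\subset \St(\tau)\subset Y$ \emph{star-like} if it contains the segments from its points to $b(\tau)$. In this case $f^{-1}(C)$ deformation retracts onto $f^{-1}(b(\tau))$ along join lines.

The next lemma rests on Cohen's theorem \cite{Co}, whose argument we recall.

\begin{lem}\label{lem:quotient}
Let $g:M\To S^n$ be a simplicial map of degree $d$ that preserves the orientation of each $n$-simplex on which it is injective. Suppose that all components of its fibers are trees or points. Then $M$ admits a branched covering of degree $d$.
\end{lem}

\begin{proof}
Let $g=g'\circ p$ be the Stein factorization, with $p:M\To M'$ simplicial. Let $\tau$ be a simplex of $M'$ with dual cell $D(\tau)$. By \cite{Co}, the preimage $p^{-1}(D(\tau))$ is a compact manifold of dimension $n-\dim\tau$ with boundary $p^{-1}(\partial D(\tau))$, and it collapses onto $p^{-1}(b(\tau))$. This fiber is collapsible, so $p^{-1}(D(\tau))$ is a ball. The cell $D(\tau)$ is the cone over $\partial D(\tau)$. Coning in order of decreasing dimension of $\tau$ therefore gives a homeomorphism $\psi:M\To M'$ that maps each $p^{-1}(D(\tau))$ onto $D(\tau)$.

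The maps $\psi$ and $p$ are homotopic, because the dual cells are contractible. We orient $M'$ such that both have degree one. Each $n$-simplex of $M'$ is the image of precisely one $n$-simplex of $M$, and $g$ is injective on the latter. Hence $g'$ preserves the orientation of every $n$-simplex, and $g'\circ\psi$ is a branched covering of degree $d$.
\end{proof}

\subsection{Triangulations of smooth manifolds}
Smoothness enters our proof only through the following lemma.

\begin{lem}\label{lem:whitney}
There is a constant $N$ such that every closed smooth manifold of dimension $n\geq 5$ has a smooth triangulation in which each simplex of codimension $i\leq4$ lies in at most $Nn^i$ simplices of dimension $n$.
\end{lem}

\begin{proof}
We embed the manifold in $\R^q$, $q=2n+1$, and use Whitney's triangulation \cite[Ch.~IV]{Wh} (cf. \cite{BKW}). It is obtained from a triangulation $\mathcal T$ of $\R^q$ that is isomorphic to the barycentric subdivision of the cubical grid and whose $(q-n-1)$-skeleton misses the manifold. Its simplices are the chains of those simplices of $\mathcal T$ that meet the manifold.

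A simplex of codimension $i$ is thus a chain in which $i$ of the dimensions $q-n,\dots,q$ are missing. A gap of length $l$ at the bottom of the chain can be filled in at most $(q+1)^l$ ways, and one in the middle in at most $(l+1)!$ ways. A gap at the top can be filled in at most $2^l(l!)^2$ ways, since a simplex of codimension $l$ in $\mathcal T$ lies in at most $2^l l!$ top simplices. The claim follows.
\end{proof}

\section{The lower bound}\label{sec:lower}

Berstein and Edmonds proved that the degree of a branched covering $M\To S^n$ is at least the rational cup length of $M$ \cite{BE}. The $n$-torus has cup length $n$. This gives the last assertion of the theorem and the inequality $d(n)\geq n$.

\section{Methods for the upper bound}

\subsection{Slits}
Let $f:M\To S^n$ be a map. We call an $(n-1)$-ball $\Delta\subset M$ a \emph{slit} if the following two conditions hold.
\begin{enumerate}
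\item The map $f$ is injective on $\Delta$, and $f(\Delta)$ is flat.
\item There is a function $\lambda\geq0$ on $\Delta$, vanishing precisely on $\partial\Delta$, and an embedding of the $n$-ball
\[
B=\{(x,t)\in\Delta\times\R \mid |t|\leq\lambda(x)\}
\]
into $M$ such that $(x,0)=x$ and $f(x,t)=f(x)$.
\end{enumerate}
We call $B$ the \emph{lens} of the slit. For $A\subset\Delta$ and $|s|<1$ the set $\{(x,s\lambda(x))\mid x\in A\}$ is the \emph{copy of $A$ at level $s$}. If $A$ is an $(n-1)$-ball, then this copy is again a slit, and its lens can be chosen between any two levels that enclose $s$.

We call $f$ a \emph{graph map} if its fibers have dimension at most one, and if the interiors of finitely many lenses cover $M$ up to a polyhedron of dimension at most $n-2$. A \emph{cycle} is a simple closed curve in a fiber. A cycle that meets the interior of a lens contains the whole vertical segment through this point. It therefore crosses the slit and all of its copies.

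\subsection{Rotation construction}
Let $I$ be an interval and let $I\To S^1$ identify its endpoints. Taking the join with the identity of $S^{n-2}$ gives a map
\[
r:S^{n-2}*I\To S^{n-2}*S^1=S^n .
\]
This is the quotient map of a fundamental domain of a rotation about $S^{n-2}$. It sends each of the two faces homeomorphically onto a flat ball, and the interior homeomorphically onto the complement of this ball.

\begin{lem}\label{lem:rotation}
Let $f$ be a graph map. Suppose there are at most $d$ slits, $d\geq1$, whose lenses have disjoint interiors, such that each cycle meets the interior of one of them. Then $M$ admits a branched covering of each degree at least $d$.
\end{lem}

\begin{proof}
A slit may be replaced by several of its copies, and if there is none we may add one. So it suffices to construct a covering whose degree is the number of slits.

Let $\Delta$ be one of them, with lens $B$. We identify $f(\Delta)$ with the flat ball in the definition of $r$. The map $f$ sends both halves of $\partial B$ homeomorphically onto $f(\Delta)$. Hence $f|_{\partial B}$ lifts through $r$ to a homeomorphism onto $\partial(S^{n-2}*I)$, which extends to a homeomorphism $\chi:B\To S^{n-2}*I$. Reflecting $I$ if necessary, we can assume that $r\circ\chi$ preserves the orientation. We replace $f$ by $r\circ\chi$ on each lens and call the resulting map $g$.

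Outside the lenses $g$ is degenerate on all $n$-simplices. So $g$ satisfies the orientation condition of Lemma \ref{lem:quotient}, and its degree is the number of slits. A fiber of $g$ arises from the corresponding fiber of $f$ by removing the open vertical segments in the lenses and adding isolated points. It contains no cycle, and Lemma \ref{lem:quotient} applies.
\end{proof}

\subsection{Markings}
A \emph{marking} of a graph map $f$ consists of finitely many slits $\Delta_\alpha$, whose lenses have disjoint interiors, and of compact polyhedra $E_\alpha\subset\Delta_\alpha$, such that every cycle meets some $E_\alpha\cap\Int\Delta_\alpha$. For $y\in S^n$ we set
\[
\nu(y)=\#\{\alpha\mid y\in f(E_\alpha)\}.
\]
We say that the family $(E_\alpha)$ has \emph{order at most $D$} if
\[
\dim\{\nu\geq r\}\leq D-r\qquad\text{for all integers } r\geq1 .
\]
The following colouring lemma does not use the condition on cycles.

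\begin{lem}\label{lem:colour}
Let $(E_\alpha)$ have order at most $D$, and let $\varepsilon>0$. Then there are finite families $\CC_1,\dots,\CC_D$ of compact polyhedra, each contained in a specified slit $\Delta_\alpha$, with the following properties.
\begin{enumerate}
\item Each $E_\alpha$ is covered by the interiors, relative to $\Delta_\alpha$, of the members that belong to $\Delta_\alpha$.
\item For each $i$ the images of the members of $\CC_i$ are pairwise disjoint. They are star-like in a triangulation of $S^n$ of mesh less than $\varepsilon$ for which $f$ is simplicial and the $\Delta_\alpha$ are subcomplexes.
\end{enumerate}
\end{lem}

\begin{proof}
We use induction on $D$. For $D=0$ all $E_\alpha$ are empty. For $D>0$ we choose triangulations as in (2) in which the $E_\alpha$ are subcomplexes. Then $\nu$ has a constant value $\nu(\tau)$ on each open simplex $\tau$ of $S^n$. We call $\tau$ \emph{critical} if $\nu(\tau)\geq1$ and $\dim\tau+\nu(\tau)=D$. For each critical $\tau$ we choose an index $\alpha(\tau)$ with $\tau\subset f(E_{\alpha(\tau)})$.

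We say that a critical $\tau$ \emph{competes} at $y$ if $\beta_\tau(y)>0$ and $y\in f(E_{\alpha(\tau)})$. Let $O_\tau$ be the set of points $y$ at which $\tau$ competes and $\beta_\tau(y)>\beta_{\tau'}(y)$ for all other competitors $\tau'$. These sets are pairwise disjoint. Each $O_\tau$ contains the segments from its points to $b(\tau)$, because the competitors do not change along such a segment before its end. Moreover, $O_\tau$ is open in $f(E_{\alpha(\tau)})$. Indeed, a simplex $\tau'$ that competes at points arbitrarily close to $y$ either competes at $y$ or satisfies $\beta_{\tau'}(y)=0$.

Let $E'_\alpha$ be the compact polyhedron obtained from $E_\alpha$ by removing the preimages of all $O_\tau$ with $\alpha(\tau)=\alpha$. This lowers $\nu$ by one on each $O_\tau$. A critical simplex competes at all points of its interior. So its interior is covered by the sets $O_\tau$, except where two positive coordinates agree, and this happens in codimension one. Hence $(E'_\alpha)$ has order at most $D-1$. The induction assumption provides families $\CC_2,\dots,\CC_D$ for it.

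The part of $E_\alpha$ not yet covered by interiors is compact, and its image splits into compact subsets of the sets $O_\tau$ with $\alpha(\tau)=\alpha$. We join each nonempty one of these subsets to $b(\tau)$ and obtain pairwise disjoint compact cones. We enlarge each cone slightly to a star-like polyhedral neighborhood in $f(\Delta_{\alpha(\tau)})$, keeping them disjoint. Their preimages in the respective slits form $\CC_1$.
\end{proof}

\subsection{Joining}
Next we connect all pieces of one colour to a single slit.

\begin{prop}\label{prop:join}
Let $n\geq4$, and let $(\Delta_\alpha,E_\alpha)$ be a marking of order at most $D$ of a graph map $f$. Then there are slits $\delta_1,\dots,\delta_e$, $e\leq D$, whose lenses have disjoint interiors, and subsets $A_i\subset\delta_i$ with the following properties.
\begin{enumerate}
\item Each $A_i$ is a disjoint union of copies, at a level $s_i\in(\frac12,1)$, of $(n-1)$-balls in the slits $\Delta_\alpha$. Over such a copy the lens of $\delta_i$ lies in the lens of $\Delta_\alpha$, between two levels in $(\frac12,1)$.
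\item The interiors of these balls relative to $\Delta_\alpha$ cover $E_\alpha$.
\end{enumerate}
In particular, every cycle meets the interior of some $\delta_i$.
\end{prop}

\begin{proof}
We apply Lemma \ref{lem:colour} with a small $\varepsilon$, discard the empty families and choose distinct levels $s_i\in(\frac12,1)$. Let $C_i$ be the union of the copies at level $s_i$ of the members of $\CC_i$, and let $X_i=f^{-1}(f(C_i))$. Let $Z$ be a polyhedron of dimension at most $n-2$ that contains all $\partial\Delta_\alpha$ and whose complement is covered by interiors of lenses. We claim that
\[
\Omega_i=M\setminus\Big(X_i\cup Z\cup\bigcup_{j\neq i}C_j\Big)
\]
is connected.

By Section \ref{sub:simplicial} the polyhedron $X_i$ is homotopy equivalent to a graph. Hence $H^{n-1}(X_i;\Z/2)=0$, and $M\setminus X_i$ is connected by duality. So is $M\setminus(X_i\cup Z)$.

The set $G_\alpha=\Int\Delta_\alpha\setminus X_i$ is connected as well. Indeed, $X_i\cap\Delta_\alpha$ is a disjoint union of cones, and such a cone meets $\partial\Delta_\alpha$ only if its vertex lies there. In the double of $\Delta_\alpha$ we thus obtain a disjoint union of contractible polyhedra, and these do not separate the sphere. Moreover, $G_\alpha$ is not contained in a single member of any family $\CC_j$. Otherwise the ball $\Delta_\alpha$ would be covered with multiplicity at most two by small closed sets, contrary to Lebesgue's covering theorem.

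Now take two points of $\Omega_i$ and a path in general position between them in $M\setminus(X_i\cup Z)$. It crosses the sets $C_j$ finitely often. Consider a crossing with the copy of a member $C\subset\Delta_\alpha$ of $\CC_j$. We choose a path in $G_\alpha$ from the corresponding point of $C$ to a point just outside $C$. We follow this path on one side of the level $s_j$, cross the level at its end, and return on the other side. The detour avoids $X_i$, which is a union of fibers, and after a small perturbation it avoids $Z$. This removes the crossing and proves the claim.

Each component of $C_i$ can be left by a short segment that runs at level $s_i$ into $\Omega_i$. So we can connect the components of $C_i$ in a tree-like pattern by arcs whose interiors lie in $\Omega_i$, and which begin and end with such segments. The fibers through an arc sweep out a set of dimension at most two. Since $n\geq4$, general position allows us to assume that $f$ is injective on the union $T_i$ of $C_i$ and its arcs. We can also assume that arcs of different colours are disjoint. The polyhedron $T_i$ is collapsible, because it consists of cones joined by arcs in a tree-like pattern.

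In the interior of a lens, an arc on which $f$ is injective is the graph of a function on an arc in the slit. We cover our arcs by finitely many such charts and extend these functions one chart after the other. This continues the level-$s_i$ copies of the slits along the arcs to a hypersurface $H_i\supset T_i$, which near the arcs is locally a graph over an open part of a slit. The map $f$ is locally injective on $H_i$, with locally flat image, and it is injective on $T_i$. Hence a small regular neighborhood $\delta_i$ of $T_i$ in $H_i$ is a ball that is mapped injectively onto a flat ball.

We choose $\delta_i$ as the union of a regular neighborhood $A_i$ of $C_i$ and thin handles along the arcs. Over $A_i$ the given lenses provide a lens close to level $s_i$. It continues along the handles, since an interval bundle over a ball is trivial. The $T_i$ meet each other only in the boundaries $\partial\Delta_\alpha$, and there they lie at different levels. So sufficiently thin lenses have disjoint interiors.
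\end{proof}

\subsection{General position}
From now on we consider graph maps that come with a factorization
\[
f:M\xrightarrow{\ \pi\ }K\xrightarrow{\ \varphi\ }\R^n\subset S^n,
\]
where $\pi$ is onto a polyhedron $K$ of dimension $n-1$ and $\varphi$ is finite-to-one. For a marking and $k\in K$ we set $\mu(k)=\#\{\alpha\mid k\in\pi(E_\alpha)\}$. Let $c\geq1$ be an integer and let $P\subset K$ be a compact polyhedron. We call the marking \emph{$c$-sparse outside $P$} if
\[
\dim\{k\in K\setminus P\mid\mu(k)\geq r\}\leq n-r/c\qquad\text{for all } r\geq1 .
\]

\begin{lem}\label{lem:general}
Suppose the marking is $c$-sparse outside $P$. Then $\varphi$ can be perturbed such that $f$ remains a graph map with the same marking and
\begin{equation}\label{eq:general}
\dim\Big\{y\;\Big|\sum_{k\in\varphi^{-1}(y)\setminus P}\mu(k)\geq r\Big\}\leq n-r/c\qquad\text{for all } r\geq1 .
\end{equation}
\end{lem}

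\begin{proof}
We triangulate such that $\varphi$ is simplicial and such that $P$, the $\pi(E_\alpha)$ and the images of all slits in use are subcomplexes. The latter include the finitely many slits in the definition of a graph map. Then $\mu(\kappa)\leq c(n-\dim\kappa)$ on each open simplex $\kappa$ outside $P$.

We move the images of the vertices of the barycentric subdivision of $K$ slightly and extend linearly. On each simplex of $K$ and on the image of each slit this changes $\varphi$ by a homeomorphism of $S^n$. So $\varphi$ remains injective on simplices, and slits remain slits.

For points $k_1,\dots,k_p$ in distinct open simplices $\kappa_1,\dots,\kappa_p$, ordered by dimension, the matrix $(\beta_{\kappa_i}(k_j))$ is triangular with positive diagonal. Hence $\varphi(k_1),\dots,\varphi(k_p)$ can be moved independently. For a generic perturbation the intersection of the sets $\varphi(\kappa_i)$ therefore has dimension at most $n-\sum_i(n-\dim\kappa_i)$. This implies \eqref{eq:general}.
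\end{proof}

We will use the following remark in different dimensions $m$. If a marking satisfies $\dim\{\nu\geq r\}\leq m-r/c$ for all $r$, then its order is at most $cm$. Indeed, the set is empty unless $r\leq cm$, and in this case $m-r/c\leq cm-r$.

\section{Proof of the main result}

We first treat the torus, for which the methods above suffice. Then we show that a marking only needs to be sparse outside a set of codimension five. Finally, we construct such a marking on every smooth manifold.

\subsection{Products with a circle}
Let $n\geq4$ and $M=K\times S^1$, where $K$ is a closed, connected, oriented manifold with a locally flat immersion $\varphi:K\To\R^n$. Let $\pi$ be the projection. We choose a fine triangulation of $K$. For each vertex $v$ we choose a ball that contains the dual cell of $v$ in its interior and is embedded by $\varphi$. These balls show that $\varphi\circ\pi$ is a graph map.

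We place the balls at distinct points of $S^1$ and mark the dual cells. An intersection of $r$ of these cells has dimension at most $n-r$, so the marking is $1$-sparse outside the empty set. By Lemma \ref{lem:general} we can assume that its order is at most $n$. Since the $(n-1)$-torus embeds in $\R^n$ as a locally flat hypersurface, Proposition \ref{prop:join} and Lemma \ref{lem:rotation} give

\begin{lem}\label{lem:torus}
The manifolds $K\times S^1$ above, and in particular the $n$-torus, admit a branched covering of degree $n$.
\end{lem}

\subsection{Induction over links}

\begin{lem}\label{lem:links}
Suppose a marking is $c$-sparse outside a polyhedron $P$ of dimension $j\leq n-5$, and that all fibers of $\pi$ over $P$ are single points. Then, after a perturbation of $\varphi$, there is a marking that is $c$-sparse outside a polyhedron $P'\subset P$ of dimension less than $j$.
\end{lem}

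\begin{proof}
We can assume \eqref{eq:general}. We triangulate such that $\pi$ and $\varphi$ are simplicial, such that $P$ and all slits, lenses and marked sets are subcomplexes, and such that the functions $t$ and $\lambda$ of the lenses are linear on simplices. We identify $P$ with its preimage in $M$ and let $P'$ be its $(j-1)$-skeleton.

\emph{The link.} Let $\sigma$ be a $j$-simplex of $P$ and let $L$ be its link in $M$. This is a sphere of dimension $m=n-j-1\geq4$. Since the fibers over $P$ are points, the open star of $\sigma$ is the full preimage of the open star of $\pi(\sigma)$. On the closed star $\sigma*L$ the map $f$ is the join of $f|_\sigma$ and a map $f_L$ from $L$ to the link $S^m$ of $f(\sigma)$.

A lens that meets the open star contains $\sigma$. Then $\sigma$ lies in the boundary of the corresponding slit, as all other points of the lens lie on nontrivial vertical segments. The link of $\sigma$ in this slit is a slit for $f_L$, and its lens is the link of $\sigma$ in the given lens. So $f_L$ is a graph map. Each cycle of $f_L$ yields cycles of $f$ in the open star. Hence the links of $\sigma$ in the $\Delta_\alpha$ and the $E_\alpha$ form a marking of $f_L$.

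Taking the open join with $f(\sigma)$ raises dimensions by $j+1$, and the open star of $\sigma$ meets $P$ only in $\sigma$. So \eqref{eq:general} shows that this marking satisfies $\dim\{\nu\geq r\}\leq m-r/c$. Its order is thus at most $cm$. Proposition \ref{prop:join} provides slits $\delta_1,\dots,\delta_e\subset L$ with $e\leq cm$, subsets $A_i\subset\delta_i$ and levels $s_i$.

\emph{The new slits.} On $\sigma*L$ let $u$ be the sum of the barycentric coordinates at the vertices of $L$, and let $w$ be the smallest barycentric coordinate at a vertex of $\sigma$. Both functions are constant on the fibers of $\pi$. The sets $\{u<w/2\}$ for different $j$-simplices $\sigma$ are disjoint. For $a>0$ the set $\{u\leq aw\}$ is the join of $\partial\sigma$ with a smaller concentric copy of the cone $b(\sigma)*L$.

We remove $\{u<w/3\}$ from each $\Delta_\alpha$. If $\Delta_\alpha$ contains $\sigma$, this takes off a ball that meets $\partial\Delta_\alpha$ in an $(n-2)$-ball, so a ball remains. We give it a lens between the levels $\pm\frac12$. Moreover, we add the slits
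\[
\Delta_{\sigma,i}=\big((\sigma*\delta_i)\cap\{u\leq w/3\}\big)\cup\big((\sigma*A_i)\cap\{u\leq w/2\}\big).
\]
The set $\Delta_{\sigma,i}$ is the join of $\partial\sigma$ with a ball, namely with a cone over $\delta_i$ to which a collar on $A_i$ is attached. So it is a ball. It is mapped injectively into the flat ball $f(\sigma)*f_L(\delta_i)$, and we choose its lens inside the join of $\sigma$ with the lens of $\delta_i$. The old lenses now lie in $\{u\geq w/3\}$. In $\{u>w/3\}$ the new ones lie above level $\frac12$, by Proposition \ref{prop:join}(1). So all lenses have disjoint interiors.

\emph{The new marked sets.} On the link of $\sigma$ in each original slit $\Delta_\alpha$ we choose a PL function $a_i$ with values in $[0,1]$. We take it to be positive precisely on the relative interiors of those balls whose copies make up $A_i$. We extend it linearly along join lines, with value zero on $\sigma$. Then $a_i\leq u$. By Proposition \ref{prop:join}(2), at each point of the join of $\sigma$ with its link in $E_\alpha$ some $a_i$ is positive unless $u=0$.

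We choose numbers $\gamma_1,\dots,\gamma_e\in(0,1)$. At a point $x$ of this join we compare the weights
\[
3u(x)-w(x),\qquad \gamma_1a_1(x),\ \dots,\ \gamma_ea_e(x).
\]
We keep $x$ in $E_\alpha$ if the first weight is maximal. We put the copy of $x$ at level $s_i$ into the marked set of $\Delta_{\sigma,i}$ if $\gamma_ia_i(x)$ is maximal. Suppose that $u(x)>0$. Then the first case implies $u>w/3$. The second case implies $u<w/2$ and $a_i(x)>0$.

Hence the new marked sets are compact polyhedra in their slits, and nothing changes where $u\geq w/2$ and $u>0$. A cycle through a point $x\in E_\alpha\cap\Int\Delta_\alpha$ passes through all copies of $x$. So it still meets a marked set in the interior of its slit. Doing this for all $\sigma$ gives a marking. Let $\mu'$ be its counting function on $K$.

\emph{Sparseness.} On the interior of $\sigma$ we have $\mu'\leq e\leq c(n-j)$, as required. Outside $P'$ and the sets $\{u<w/2\}$ we have $\mu'=\mu$. It remains to consider points $k$ with $0<u<w/2$ in an open simplex $\kappa$ of $K$.

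There are $\mu(\kappa)$ old marked points over $k$, and $\mu'(k)$ is the total number of maximal weights at these points. Write $\mu'(k)=\mu(\kappa)+l$. Since $f_L$ is injective on $A_i$, each function $a_i$ is positive at no more than one of these points. At each of them we select one maximal weight, namely the first weight whenever possible. The $l$ remaining maximal weights then give $l$ equations. These determine $l$ different numbers $\gamma_i$ in terms of $k$ and the other $\gamma_i$. So for generic $\gamma_1,\dots,\gamma_e$ the points $k\in\kappa$ with a given value of $l$ form a set of dimension at most
\[
\dim\kappa-l\ \leq\ n-\mu(\kappa)/c-l\ \leq\ n-\mu'(k)/c .
\]
Thus the new marking is $c$-sparse outside $P'$.
\end{proof}

We apply Lemma \ref{lem:links} until $P$ is empty. By Lemma \ref{lem:general} we then obtain a marking of order at most $cn$. Together with Proposition \ref{prop:join} and Lemma \ref{lem:rotation} this proves

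\begin{prop}\label{prop:criterion}
Let $n\geq5$. Suppose a graph map $\varphi\circ\pi$ on $M$ has a marking that is $c$-sparse outside a polyhedron of dimension at most $n-5$ over which the fibers of $\pi$ are single points. Then $M$ admits a branched covering of each degree at least $cn$.
\end{prop}

\subsection{Construction of a graph map}
Let $n\geq5$ and let $T$ be a triangulation of $M$ with the property in Lemma \ref{lem:whitney}. Let $\Sigma$ be its $(n-5)$-skeleton. We star all simplices of codimension at most four, in order of decreasing dimension, and call the resulting triangulation $T'$. We refer to the added vertices as \emph{new}.

The $n$-simplices of $T'$ are the joins $b(\tau_0)*\dots*b(\tau_4)*\tau_5$, where $\tau_0\supset\dots\supset\tau_5$ are simplices of $T$ and $\tau_i$ has codimension $i$. So each simplex of $T'$ has at most five new vertices, and those without a new vertex form $\Sigma$. A new vertex $b(\tau_i)$ lies in at most
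\[
Nn^i\cdot i!\cdot n^{5-i}\ \leq\ N':=24Nn^5
\]
simplices of dimension $n$.

We define $h:M\To\R^{n-1}$ to be linear on the simplices of $T'$. We send the old vertices to generic points of $\R^{n-2}\times\{0\}$ and the new vertices to generic points of $\R^{n-2}\times(0,\infty)$. Then $h$ is injective on each $(n-1)$-simplex, and $h^{-1}(\R^{n-2}\times\{0\})=\Sigma$.

Let $h=\bar h\circ\pi$ be the Stein factorization, with $\pi:M\To K$. We set $\varphi=(\bar h,0):K\To\R^n$ and $f=\varphi\circ\pi$. The fibers of $h$ through $\Sigma$ are finite. So the fibers of $\pi$ over $\pi(\Sigma)$ are single points.

In an $n$-simplex $\rho$ of $T'$ the fibers of $h$ are parallel segments, none of which lies in a facet. Their midpoints form a slit $\Delta_\rho$ with lens $\rho$. Each $(n-1)$-simplex is a slit as well, with a lens in the two adjacent $n$-simplices. The interiors of these lenses cover the complement of the $(n-2)$-skeleton of $T'$. Hence $f$ is a graph map.

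\begin{lem}\label{lem:local}
For each $k\in K\setminus\pi(\Sigma)$ there is a set $\mathcal S(k)$ of at most $5nN'$ simplices of dimension $n$ such that every cycle over a point near $k$ meets the interior of one of them.
\end{lem}

\begin{proof}
We call a point of the graph $\Gamma=\pi^{-1}(k)$ \emph{singular} if it lies in the $(n-2)$-skeleton of $T'$. If there is no singular point, then $\Gamma$ is a circle and the nearby fibers are parallel circles. In this case one simplex suffices.

Otherwise let $\mathcal S(k)$ consist of all $n$-simplices that contain a singular point of $\Gamma$. The rest of $\Gamma$ is a disjoint union of open arcs, along which $\pi$ is locally a product. So a cycle close to $\Gamma$ has to pass close to a singular point. There it runs through the interior of a simplex in $\mathcal S(k)$.

It remains to count. Each singular point lies in an open simplex of dimension at most $n-2$ that has a new vertex. Among these simplices we choose a maximal family whose sets of new vertices are pairwise disjoint. The images of points in different members can be moved independently by moving new vertices. For $n$ such points, having the same image amounts to $(n-1)^2$ conditions, while the points depend on at most $n(n-2)$ parameters. Since $h$ is generic, the family has fewer than $n$ members. Together they have at most $5n$ new vertices. By maximality, every simplex in $\mathcal S(k)$ contains one of these vertices.
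\end{proof}

We triangulate such that $\pi$ is simplicial and all simplices of $T'$ are subcomplexes. For a simplex $\kappa\not\subset\pi(\Sigma)$ of $K$ we set $\mathcal S(\kappa)=\mathcal S(b(\kappa))$. The fibers over an open simplex are homeomorphic by maps that respect subcomplexes. So the conclusion of Lemma \ref{lem:local} holds for $\mathcal S(\kappa)$ over all of $\St(\kappa)$.

Let $U_\kappa$ be the set of points in the closure of $\St(\kappa)$ at which $\beta_\kappa\geq\beta_{\kappa'}$ for all $\kappa'\not\subset\pi(\Sigma)$. A point $k\notin\pi(\Sigma)$ lies in at least one and at most $n$ of these sets, and $k\in U_\kappa$ implies $k\in\St(\kappa)$. Hence the sets
\[
E_\rho=\Delta_\rho\cap\pi^{-1}\Big(\bigcup_{\kappa\,:\,\rho\in\mathcal S(\kappa)}U_\kappa\Big)
\]
form a marking with $\mu\leq c:=5n^2N'$ outside $\pi(\Sigma)$. Since $\dim K=n-1$, this marking is $c$-sparse outside $\pi(\Sigma)$. We have $cn=120Nn^8$, where we take $N$ to be an integer. So Proposition \ref{prop:criterion} gives

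\begin{lem}\label{lem:final}
Let $n\geq5$. If $M$ has a triangulation in which each simplex of codimension $i\leq4$ lies in at most $Nn^i$ simplices of dimension $n$, then $M$ admits a branched covering of each degree $d\geq120Nn^8$.
\end{lem}

The theorem now follows from Lemmas \ref{lem:whitney}, \ref{lem:torus} and \ref{lem:final} together with Section \ref{sec:lower}.

\section{Towards the optimal degree}\label{sec:outlook}

The colouring, the joining and the induction over links do not increase the constant $c$. All of the gap between $n$ and $Cn^8$ comes from the first marking. By Proposition \ref{prop:criterion}, a manifold of dimension $n\geq5$ is an $n$-fold branched cover of $S^n$ as soon as it has a graph map with the following two properties.
\begin{enumerate}
\item The fibers of $\pi$ are single points over a polyhedron $P\subset K$ of dimension at most $n-5$.
\item There is a marking that is $1$-sparse outside $P$.
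\end{enumerate}
We do not know whether every manifold has such a map. The restriction on the dimension of $P$ comes from Proposition \ref{prop:join}, whose proof needs dimension at least four in order to separate the images of arcs. So one might first look for a substitute for this proposition in links of dimension two and three.

\end{document}
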